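\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}\def\A{\mathbb{A}}
\def\cO{\mathcal{O}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cX{\mathcal{X}}\def\cT{\mathcal{T}}\def\cU{\mathcal{U}}
\def\bG{\mathbf{G}}\def\bH{\mathbf{H}}\def\bN{\mathbf{N}}
\def\f{\mathbf{f}}\def\E{\mathbf{E}}
\def\n{\mathfrak{n}}\def\p{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
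\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Ver}{Ver}\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\setcounter{tocdepth}{1}
\numberwithin{equation}{section}

\title[The main conjecture for Hilbert modular forms at Eisenstein primes]
{The Iwasawa main conjecture for Hilbert modular forms of weight $2$ at Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cyclotomic Iwasawa main conjecture for a $p$-ordinary Hilbert newform of parallel weight $2$ and trivial character over a totally real field $F$, when the form is congruent to an Eisenstein series of the parity considered by Greenberg and Vatsal, and $p\ge[F:\Q]+2$ is prime to the level and the discriminant. No $\mu$-invariant is assumed to vanish. The main step is Kato's divisibility over $F$, with no hypothesis on the residual representation.
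\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Introduction}

This paper passes from a congruence between a Hilbert cusp form and an Eisenstein series to the main conjecture for the cusp form. Over $\Q$ this was done by R. Greenberg and V. Vatsal \cite{GV}, who combined such a congruence with a divisibility proved by K. Kato \cite{Ka}. Y. Hirano \cite{H1,H2} extended the congruence to totally real fields. Kato's Euler system has no known counterpart there, and we obtain the divisibility from CM points instead.

Let $F\ne\Q$ be a totally real field of degree $d$, and $p$ an odd prime unramified in $F$. Let $\f$ be a Hilbert newform over $F$ of parallel weight $2$, trivial character and level $\n$ prime to $p$, which is ordinary at all $v\mid p$. Let $\cO$ be a sufficiently large $p$-adic coefficient ring, with uniformizer $\varpi$. Let $(\rho,V)$ be the Galois representation of $\f$, with cyclotomic determinant, and $T\subset V$ any stable lattice. For $v\mid p$, let $V_v^-$ be the unramified quotient of $V$, on which Frobenius acts by the unit root $\alpha_v$, and let $T_v^-$ be the image of $T$ in it.

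Let $F_\infty$ be the cyclotomic $\Z_p$-extension, with Galois group $\Gamma$. Let $X(\f)$ be the Pontryagin dual of
\[
\ker\Big(H^1(F_\infty,V/T)\to\prod_{w\nmid p}H^1(F_{\infty,w},V/T)\times\prod_{w\mid p}H^1(I_w,V_w^-/T_w^-)\Big).
\]
We put $\Char X(\f)=0$ if $X(\f)$ is not a torsion $\cO[[\Gamma]]$-module. The $p$-adic $L$-function $\mathscr{L}_p(\f)\in\cO[[\Gamma]][1/p]$ is determined by
\begin{equation}\label{interp}
\mathscr{L}_p(\f)(\chi)=\prod_{v\mid p}\gamma(1,\alpha_v\chi_v)^{-1}\cdot\frac{L^{p}(\f,\chi,1)}{\Omega_\f}
\end{equation}
for $\chi$ of finite order. Here $\alpha_v$ is viewed as an unramified character, $\gamma$ is Tate's local factor, and $\Omega_\f$ is the canonical period of \S\ref{period}. In particular $\mathscr{L}_p(\f)(\mathbf{1})=\prod_{v\mid p}(1-\alpha_v^{-1})^2L(\f,1)/\Omega_\f$. Let $\omega$ be the cyclotomic character modulo $p$.

\begin{thm}[=Theorem \ref{thm:main}]\label{A}
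Assume that $p\ge d+2$, and that the semisimplification of $T/\varpi$ is $\psi\oplus\omega\psi^{-1}$, where $\psi$ is totally odd and unramified above $p$. Then $\mathscr{L}_p(\f)$ belongs to $\cO[[\Gamma]]$, and
\[
\Char X(\f)=(\mathscr{L}_p(\f))\quad\text{in }\cO[[\Gamma]].
\]
\end{thm}

The divisibility on which this rests needs neither of the two assumptions.

\begin{thm}[=Theorem \ref{thm:div}]\label{B}
If $\f$ has no complex multiplication, then $\Char X(\f)$ divides $\mathscr{L}_p(\f)$ in $\cO[[\Gamma]][1/p]$. In particular, $X(\f)$ is torsion whenever $\mathscr{L}_p(\f)\neq0$.
\end{thm}

For elliptic curves, Theorem \ref{A} gives the rank zero $p$-converse theorem, and the $p$-part of the Birch and Swinnerton-Dyer formula in rank zero with the period $\Omega_\f$ (Corollary \ref{BSD}, Example \ref{example}).

The closest earlier result is \cite[Theorem 0.1]{H2}. It proves that the two $\lambda$-invariants agree for certain twists of $\f$, assuming that $F$ has narrow class number $1$, that some cohomology groups are torsion-free, and that some classical $\mu$-invariants vanish. Theorem \ref{A} determines the ideal itself and has none of these hypotheses. The work of X. Wan \cite{Wan}, which extends that of C. Skinner and E. Urban \cite{SU}, assumes that $T/\varpi$ is irreducible, and its divisibility is opposite to that of Theorem \ref{B}. Over $\Q$, Eisenstein primes of the other parity are treated in \cite{CGS}.

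\begin{rem}
(1) We do not prove that $\mathscr{L}_p(\f)\ne0$ in general. It is non-zero if some $L(\f,\chi,1)$ is non-zero. In the setting of Theorem \ref{A} it is also non-zero if the $\mu$-invariant of $\psi$ vanishes.

(2) Unlike \cite{H1,H2}, we require $\f$ to have trivial character. For the other parities of $\psi$, and for $p<d+2$, we obtain only Theorem \ref{B}.
\end{rem}

The proof takes place over power series rings whose extra variables are limits of tame characters. Over each such ring there is an algebraic element $A$ and an analytic element $L$. We proceed in five steps.

\textbf{Step 1.} To reduce divisibility to a formula at trivial zeros.

We add auxiliary primes whose Euler factors vanish. The new elements $A'$ and $L'$ have Taylor coefficients $\delta(A')$ and $\delta(L')$ along this trivial zero, and $\delta(A')$ can be made non-zero at a given point. It therefore suffices to prove $\delta(A')L=\delta(L')A$. This is an identity, so it may be checked at characters of finite order.

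\textbf{Step 2.} To compare zeros in anticyclotomic families.

CM points on Shimura curves show that $L$ vanishes where $A$ does.

\textbf{Step 3.} To prove the identity over a CM field.

A character $\chi$ of the real subfield becomes trivial after a cyclic base change. Step 2 then gives information on a product over all powers of $\chi$. We choose the auxiliary primes so that only $\chi^{\pm1}$ acquire a trivial zero, which isolates the desired factor.

\textbf{Step 4.} To descend to $F$.

Inert auxiliary primes separate $\f$ from a quadratic twist in the same way. This proves Theorem \ref{B}.

\textbf{Step 5.} To prove that $L/A$ is a unit.

In the Eisenstein case $A$ and $L$ agree modulo $\varpi$ up to a unit. With enough tame variables their reductions are non-zero.

Several tools are borrowed. Ultraprimes are due to N. Sweeting \cite{Sw}, and $p$-adic $L$-functions in tame variables appear in \cite{MT,KN}. Tame variables are used over $\Q$ in \cite{OA} to make determinants non-zero modulo $p$. The choice of primes in Step 1 is that of \cite{MR}. Step 2 follows M. Bertolini and H. Darmon \cite{BD} and J. Nekov\'a\v{r} \cite{N2}. The use of integral $p$-adic Hodge theory in Step 5 is Hirano's \cite[\S7]{H1}. The new argument is the isolation of a single twist in Steps 3 and 4.

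In \S\ref{S1} and \S\ref{S2} we introduce the families and the elements $A$ and $L$. Step 1 is carried out in \S\ref{S3}, Step 2 in \S\ref{S4}, and Steps 3 and 4 in \S\ref{S5}. In \S\ref{S6} we prove Theorem \ref{A}, using a congruence whose proof occupies \S\ref{S7}.

\tableofcontents

\subsection{Notation}

We fix an isomorphism $\overline{\Q}_p\simeq\C$ and enlarge $\cO$ when convenient. Its residue field is $\kappa$. For a number field $M$, $G_M$ is its absolute Galois group, $G_M''$ the second closed derived subgroup, and $\Fr_v$ an arithmetic Frobenius element. A superscript on an $L$-function lists the omitted Euler factors. We write $a\doteq b$ when $a$ and $b$ differ by a unit, and we put
\[
a(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix},\qquad
u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Until the end of \S\ref{S5}, $\f$ has no complex multiplication.

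\section{Families of characters}\label{S1}

This section sets up the families over which we work.

\subsection{The image of the Galois representation}

Call $M/F$ \emph{admissible} if it is a succession of cyclic extensions and its ramification indices above $p$ are powers of $p$. The base change $\f_M$ is then cuspidal and ordinary, and $\omega$ is ramified at every $v\mid p$. From now on $M$ is admissible. Everything in \S\S\ref{S1}--\ref{S3} applies equally to quadratic twists of $\f_M$ unramified above $p$.

\begin{lem}\label{image}
Put $S=\rho(G_M'')$.
\begin{enumerate}[$(1)$]
\item $S$ acts absolutely irreducibly and contains a unipotent element $\tau\ne1$.
\item A fixed power of $p$ kills $H^0(S,T/\varpi^m)$ and $H^1(S,T/\varpi^m)$ for all $m$.
\item Every coset of $S$ in $\SL(V)$ contains an element whose eigenvalues are not roots of unity.
\end{enumerate}
\end{lem}
\begin{proof}
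Since $\f$ has no complex multiplication, the Lie algebra $\mathfrak g$ of $\rho(G_M)$ is reductive and acts absolutely irreducibly. Inertia at $p$ provides an element of $\mathfrak g$ with eigenvalues $1,0$. The eigenspaces for $\pm1$ of its adjoint action are non-zero, since otherwise $\mathfrak g$ would preserve a line. They consist of nilpotent elements and lie in the semisimple algebra $[\mathfrak g,\mathfrak g]$, which is the Lie algebra of $S$. This proves (1), also for open subgroups of $S$.

The theorems of Lazard and Whitehead give $H^0(S,V)=H^1(S,V)=0$. The groups $H^i(S,T)$ are finitely generated, so (2) follows.

The differences of elements of an open subgroup of $S$ span $\End(V)$. Hence the trace takes infinitely many values on each coset. Only finitely many roots of unity are at most quadratic over $\cO[1/p]$, which proves (3).
\end{proof}

\subsection{Ultraprimes and families}

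Fix a non-principal ultrafilter $\cU$ on the positive integers. Limits, and the words ``almost all $n$'', refer to $\cU$. An \emph{ultraprime} is a sequence $v=(v_n)$ of primes of $M$. It is \emph{moving} if $Nv_n\to1$ in $\Z_p$. A prime is regarded as a constant ultraprime.

Let $\bG$ and $\bH$ be the groups of sequences in $G_M$ and $G_M''$. For $g\in\bG$ put $\rho(g)=\lim\rho(g_n)$. An ultraprime has a decomposition group, an inertia group and a Frobenius element in $\bG$. By Chebotarev's theorem, given $g\in\bG$ and finite Galois extensions $E_n/M$, there are ultraprimes with $\Fr_{v_n}=g_n$ on $E_n$. We say that they \emph{have Frobenius $g$} when the $E_n$ are large enough to split all the data in use.

\begin{defn}
A \emph{family} $\cF$ over $M$ consists of a group $\cG\simeq\Z_p^s$, a finite set $Q=(Q_n)$ of distinct ultraprimes prime to $p\n$, homomorphisms $G_M\to\cG/p^n$, and a character $y$ of $G_M$ of $p$-power order. The $n$-th homomorphism and $y$ must be unramified outside $p$ and $Q_n$. Unless stated otherwise, $y=1$.
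\end{defn}

Let $\Psi_n:G_M\to\cO[\cG/p^n]^\times$ be the product of $y$ and the $n$-th homomorphism. Put $\Lambda=\cO[[\cG]]$ and $\Psi=\lim\Psi_n:\bG\to\Lambda^\times$. A \emph{point} is a continuous $\cO$-algebra homomorphism $x:\Lambda\to\overline{\Q}_p$. We also write $x$ for the character $x\circ\Psi$, and put $W_x=V\otimes x$. The Tate dual of $W_x$ is $W_{x^{-1}}$. If $v\nmid p$ and the $\Psi_n$ are unramified at $v$, the Euler factor at $v$ is
\[
P_v=\det\big(1-Nv^{-1}\Psi(\Fr_v)\Fr_v\mid V_{I_v}\big)\in\Lambda .
\]

A point $x$ is \emph{clean} if the decomposition group at $v$ has no invariants on $W_{x^{\pm1}}$ for $v\in Q$, and none on $V_v^-\otimes x^{\pm1}$ for $v\mid p$. For weight reasons, a point of finite order satisfies these conditions at every constant ultraprime.

\subsection{Towers}

Let $M_n^{\mathrm{Kum}}$ be generated over $M(\mu_{p^n})$ by the $p^n$-th roots of all $a\in M^\times$ for which $(a)$ is the $p^n$-th power of an ideal. It is metabelian over $M$ and unramified outside $p$. Call $g\in\bG$ \emph{split} if each $g_n$ fixes $M_n^{\mathrm{Kum}}$. Elements of $\bH$ are split, and so are inertia elements away from $p$.

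If $v$ has split Frobenius, then $(\mathfrak o_M/v_n)^\times/p^n\simeq\Z/p^n$ injects into the quotient by $p^n$ of the ray class group of conductor $v_n$. Hence there is a character $\xi=(\xi_n:G_M\to\Z/p^n)$ which is totally ramified at $v$ and unramified elsewhere.

\begin{defn}
A \emph{step} adjoins to a family a non-empty finite set $Q_1$ of new ultraprimes and one character $\xi$, so that $\cG$ becomes $\cG\times\Z_p$. We require that $\xi$ be totally ramified at $Q_1$ and unramified outside $p$ and $Q_1$. For each $v\in Q_1$ we also require that $\Psi(\Fr_v)\ne1$, or that the eigenvalues of $\rho(\Fr_v)$ are not roots of unity. A \emph{tower} is a family obtained by at least one step from the cyclotomic family, for which $\cG=\Z_p$ and $Q=\emptyset$.
\end{defn}

The Euler factors at $Q_1$ are non-zero, for $\f$ and for its quadratic twists. A tower restricts to a tower over any quadratic extension unramified above $p$.

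By Lemma \ref{image} (3), we can always make a step at a single ultraprime with Frobenius in $\bH$ whose eigenvalues are not roots of unity. We call this an \emph{auxiliary step}. Its Euler factor is a non-zero constant. An inertia element $g$ at the new ultraprime is split and has $\rho(g)=1$, and we choose it so that $\Psi(g)$ generates the new factor $\Z_p$.

\begin{lem}\label{clean}
In a tower, the points which are not clean lie in a closed subset of codimension at least $2$.
\end{lem}
\begin{proof}
At $v\in Q$, such a point is trivial on the factor $\Z_p$ adjoined with $v$. It also annihilates an Euler factor which is non-zero on that divisor. At $v\mid p$, it is trivial on the image of inertia, which is infinite, and satisfies $x(\Fr_v)=\alpha_v^{\pm1}$. The last equation is a further non-trivial condition, because $\alpha_v$ is not a root of unity.
\end{proof}

\section{Selmer complexes and Mellin transforms}\label{S2}

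We attach two elements $A,L\in\Lambda$, each defined up to a unit, to a family with $Q\ne\emptyset$.

\subsection{The algebraic element}

Let $C_n$ be the Selmer complex \cite{N1} of $T\otimes\Psi_n$ with the following local conditions: $\ker(T\to T_v^-)$ at $v\mid p$, no condition at $Q_n$, and the unramified condition elsewhere. It is perfect, commutes with base change, and has Euler characteristic $0$.

We have $H^0(C_n\otimes\kappa)=0$ because $\omega$ is ramified above $p$, and $H^3(C_n\otimes\kappa)=0$ because $Q_n\neq\emptyset$. Thus $C_n$ is represented by a square matrix in degrees $1$ and $2$. Its minimal size is bounded, since $\#Q_n$ is bounded. Let $C$ be the complex given by the limit of these matrices, and put
\[
A=\det C\in\Lambda.
\]
For each finite quotient $R$ of $\Lambda$ we have $C\otimes R\simeq C_n\otimes R$ for almost all $n$. Hence exact sequences, localization maps and Poitou--Tate duality pass to the limit.

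Let $x$ be clean, and let $C_x$ be the fibre of $C$ at $x$. Then
\[
H^1(C_x)=\Sel(W_x),\qquad H^2(C_x)^\vee=\Sel^*(W_{x^{-1}}).
\]
These spaces are obtained from the Selmer groups of $T/\varpi^m\otimes x^{\pm1}$ by taking the limit over $n$, then over $m$, and inverting $p$. Their classes are unramified outside $p$ and $Q$, and have trivial image in the cohomology of $V_v^-\otimes x^{\pm1}$ for $v\mid p$. The classes in $\Sel^*$ are moreover trivial at $Q$. The two spaces have the same dimension, and vanish exactly when $A(x)\ne0$.

A class $b$ is represented by cocycles $b_n$ of increasing precision, and defines a cocycle $g\mapsto\lim b_n(g_n)$ on $\bG$. Put $\bN=\bH\cap\ker\rho$.

\begin{lem}\label{span}
If $b\ne0$ lies in one of these spaces, then $b|_{\bN}$ is a homomorphism whose image spans $V$.
\end{lem}
\begin{proof}
By Lemma \ref{image} (2) and inflation--restriction, a fixed power of $p$ kills the kernel of restriction from $G_M$ to $G_M''\cap\ker\rho$. So $b|_\bN\ne0$. The span of its image is $\bG$-stable.
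\end{proof}

For the cyclotomic family over $F$, the same complex has finite $H^3$, and its $H^2$ is pseudo-isomorphic to $X(\f)$ \cite[Chapters 8 and 9]{N1}. For this family we let $A$ be a generator of $\Char X(\f)$. Whether $\Gamma$ acts on $X(\f)$ directly or by inverses will not matter, by the functional equation of $\mathscr L_p(\f)$.

\subsection{The analytic element}\label{mellin}

Let $h^\circ$ be the new vector of $\f_M$, and $q$ the number of infinite places of $M$. Let $U_T\subset\A_{M,f}^\times$ be open and compact, and let $h$ be a vector fixed by $a(U_T)$. The integral of $h$ over a connected component of $M^\times\backslash\A_M^\times/U_T$ is the pairing of its class in $H^q_c$ with a Borel--Moore cycle \cite[\S\S7--8]{Hi}. We use the part of cohomology on which the components of $\GL_2(M\otimes\mathbb R)$ act trivially.

In this part the class of $h^\circ$ spans a line defined over $\cO[1/p]$. So there is one $\Omega\in\C^\times$ such that all these integrals lie in $\cO\Omega$, for all $\cO$-linear combinations of $a(U_T)$-invariant translates of $h^\circ$. For large $k$ put
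\begin{equation}\label{vector}
\mathcal D_n=\prod_{v\mid p}\alpha_v^{-k}u(\varpi_v^{-k})\big(1-\alpha_v^{-1}a(\varpi_v^{-1})\big)\prod_{v\in Q_n}\big(u(\varpi_v^{-1})-1\big),
\end{equation}
where $\varpi_v$ is a uniformizer. Take $U_T$ of level $v^k$ at $v\mid p$ and of level $v$ at $v\in Q_n$. Define
\[
L_n=\Omega^{-1}\sum_t\Psi_n(t)\int_t\mathcal D_nh^\circ\in\cO[\cG/p^n],\qquad L=\lim L_n,
\]
where $t$ runs over the components.

We compute the local zeta integrals in the Kirillov model. Up to a constant and a group element, the value of $L_n$ at a character $\chi$ is
\begin{equation}\label{value}
\prod_{v\mid p}\gamma(1,\alpha_v\chi_v)^{-1}\prod_{v\in Q_n}\chi(g_v)\cdot\frac{L^{pQ_n}(\f_M,\chi,1)}{\Omega},
\qquad g_v=\sum_{a\in(\mathfrak o_M/v)^\times}(\mathbf e_v(a)-1)[a],
\end{equation}
where $\mathbf e_v$ is a non-trivial additive character. The element $g_v$ has augmentation $-Nv$. Its image is therefore a unit of the group ring, after an unramified extension of $\cO$. By faithful flatness, the $g_v$ can be ignored when comparing principal ideals.

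\begin{prop}\label{formal}
\begin{enumerate}[$(1)$]
\item $A$ and $L$ are compatible with homomorphisms $\cG\to\cG'$. Adding an ultraprime $v$ to $Q$ multiplies both by $P_v$.
\item Let $M'/M$ be cyclic. Assume that it is quadratic and unramified at $p$ and $Q$, or of $p$-power degree and unramified outside $p$ and $Q$. On the restricted family,
\[
A^{M'}(x)\doteq\prod_\eta A(\eta x),\qquad L^{M'}(x)\doteq c\prod_\eta L(\eta x),
\]
where $c\ne0$ is a constant and $\eta$ runs over the characters of $\Gal(M'/M)$. For quadratic $\eta$, the factors are those of $\f_M\otimes\eta$.
\item Suppose that each $v\in Q$ is either moving, or constant and unramified for $\Psi_n/y$. Then $L(x)\doteq L(x^{-1})$ in the local ring at any point of finite order.
\end{enumerate}
\end{prop}
\begin{proof}
For $A$, (1) follows by comparing local conditions and (2) from Shapiro's lemma. For $L$, both follow from \eqref{value} and the inductivity of $L$-functions and $\gamma$-factors.

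In (3), Euler factors at constant ultraprimes are units at the given point. We may therefore assume that $y$ is ramified at each constant $v\in Q$. The term $-1$ at $v$ in \eqref{vector} contributes a multiple of
\begin{equation}\label{norm}
\sum_{a\in(\mathfrak o_M/v_n)^\times}\Psi_n(a).
\end{equation}
This sum is $0$ for such constant $v$, and tends to $0$ for moving $v$. Without these terms $L_n$ is a $p$-stabilized Mazur--Tate element. The action of $w$ gives its usual functional equation.
\end{proof}

By (1), the properties $A\ne0$ and $L\ne0$ are preserved by a step. In the other direction, a divisibility between $A$ and $L$ after a step implies the same divisibility before it.

\section{Trivial zeros at auxiliary primes}\label{S3}

Here we show that auxiliary primes can make the leading term of $A$ non-zero at a given point.

\subsection{The leading term}\label{lead}

Let $\cF$ be a family with $Q\neq\emptyset$. Let $g_1,\dots,g_r\in\bG$ be split elements with the same image $\gamma$ under $\Psi$, such that each $\rho(g_j)$ is unipotent and non-trivial. Let $\lambda_j$ be new ultraprimes with Frobenius $g_j$.

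Form $\cF'$ by adjoining characters $\xi_1,\dots,\xi_r$ and the ultraprimes where they ramify. We require $\xi_j$ to be totally ramified at $\lambda_j$ and unramified at $\lambda_i$ for $i\ne j$. Write
\[
A',L'\in\Lambda'=\Lambda[[t_1,\dots,t_r]],
\]
where $1+t_j$ generates the image of inertia at $\lambda_j$. Let $P\in\Lambda$ be the product of the new Euler factors. We normalize $A'$ and $L'$ by
\[
A'|_{t=0}=PA,\qquad L'|_{t=0}=PL.
\]
Let $\delta(\cdot)\in\Lambda$ denote the coefficient of $t_1\cdots t_r$, and let $\cX$ be the set of points of $\cF$ with $x(\gamma)=1$.

\begin{lem}\label{shape}
Put $s_j=\Psi'(\Fr_{\lambda_j})-1$. Then $A'\in\prod_j(s_j^2,t_j)$. In particular, for $x\in\cX$,
\[
A'\equiv\delta(A')(x)\,t_1\cdots t_r
\]
modulo the $(r+1)$-st power of the maximal ideal at $(x,0)$.
\end{lem}
\begin{proof}
Since $Q\ne\emptyset$, Poitou--Tate duality shows that $H^2(C')$ surjects onto the sum of the local groups $H^2$ at the $\lambda_j$. The $j$-th group is the quotient of $T\otimes\Lambda'$ by $t_j$ and $(1+s_j)\rho(g_j)-1$. Its Fitting ideal is contained in $(s_j^2,t_j)$, while that of $H^2(C')$ is $(A')$.
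\end{proof}

\begin{prop}\label{unit}
Let $x$ be clean, and let $g\in\bG$ be split with $\rho(g)=1$ and $x(g)=1$. Put $r=\dim H^1(C_x)$. There exist $h_1,\dots,h_r\in\bH$ with $\rho(h_j)=\tau$ and the following property. If $\cF'$ is formed with $g_j=h_jg$, and the Euler factors at the new ultraprimes other than the $\lambda_j$ are non-zero at $x$, then $\delta(A')(x)\ne0$.
\end{prop}
\begin{proof}
Fix $h_0\in\bH$ with $\rho(h_0)=\tau$. Let $b\in\Sel(W_x)$ and $b^*\in\Sel^*(W_{x^{-1}})$ be non-zero. For $h\in\bN$ we have $b(hh_0g)=b(h)+b(h_0g)$. By Lemma \ref{span}, this vanishes in the line $V/(\tau-1)V$ on at most one coset of a subgroup of infinite index. The same holds for $b^*$, so some $h$ makes both values non-zero. By induction we obtain $g_1,\dots,g_r$ such that evaluation gives isomorphisms
\begin{equation}\label{eval}
\Sel(W_x)\simeq\bigoplus_jW_x/(\tau-1),\qquad \Sel^*(W_{x^{-1}})\simeq\bigoplus_jW_{x^{-1}}/(\tau-1).
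\end{equation}

Relaxing the local conditions gives an exact sequence
\[
0\to H^1(C_x)\to H^1(C'_x)\to\bigoplus_jW_x^{\tau=1}\to H^2(C_x)\to H^2(C'_x)\to\bigoplus_jW_x/(\tau-1)\to0.
\]
The middle map is dual to the second map in \eqref{eval}, so it is bijective. Hence $H^1(C'_x)=\Sel(W_x)$ and $H^2(C'_x)=\bigoplus_jW_x/(\tau-1)$.

Restrict $C'$ to the formal curve $t_1=\dots=t_r=t$ through $(x,0)$. Its Bockstein map $H^1(C'_x)\to H^2(C'_x)$ is cup product with $\sum_j\xi_j$. The class $b$ is unramified at $\lambda_j$, so the local cup product there is $\pm b(g_j)$. Thus the Bockstein map is the first map in \eqref{eval}, up to sign. It is bijective, so $A'$ vanishes on the curve to order exactly $r$. Now apply Lemma \ref{shape}.
\end{proof}

\begin{cor}\label{nonzero}
Every tower extends to a tower with $A\ne0$.
\end{cor}
\begin{proof}
Make an auxiliary step, with inertia element $g$. By Lemma \ref{clean} there is a clean point with $x(g)=1$. Apply Proposition \ref{unit}.
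\end{proof}

\subsection{The trivial zero formula}

For $x\in\cX$ consider the congruence
\begin{equation}\label{star}
A(x)L'(x,t)\equiv L(x)A'(x,t)\pmod{(t_1,\dots,t_r)^{r+1}}.
\end{equation}
It implies that $\delta(A')L=\delta(L')A$ at $x$.

\begin{lem}\label{regular}
Suppose that $P\ne0$, and that $A'$ divides $L'$ in the local ring at $(x,0)$. Then \eqref{star} holds at $x$.
\end{lem}
\begin{proof}
Write $L'=RA'$. Setting $t=0$ and cancelling $P$ gives $L(x)=R(x,0)A(x)$. By Lemma \ref{shape}, $A'(x,t)\in(t_1,\dots,t_r)^r$, and \eqref{star} follows.
\end{proof}

\section{CM points and the vanishing of Selmer groups}\label{S4}

In this section we compare the zeros of $A$ and $L$ in anticyclotomic families. Only vanishing is at issue, so bounded powers of $p$ are harmless. This is why no residual hypothesis is needed.

Let $F'$ be an admissible totally real field of even degree. Let $K'/F'$ be a CM extension which is split at the primes dividing $p\n$ and ramified at some finite prime. Fix an auxiliary prime $v_0\nmid p\n$ of $F'$.

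\begin{thm}\label{support}
Let $\cF$ be a family over $K'$ whose characters are anticyclotomic and ramified only at primes split over $F'$, with $Q$ non-empty and stable under conjugation. Let $z$ be a clean point with $z^2\ne1$, such that $W_{z^{-1}}$ has no local invariants at the primes dividing $\n v_0$. If $L(z)\ne0$, then $A(z)\ne0$.
\end{thm}
\begin{proof}
Suppose that $L(z)\ne0$ and that $0\ne b^*\in\Sel^*(W_{z^{-1}})$.

\textbf{Step 1.} \emph{Toric sums.}
Let $B\supset K'$ be the totally definite quaternion algebra over $F'$ which is unramified at all finite places. The new vector of the Jacquet--Langlands transfer of $\f_{F'}$ is a function
\[
\phi:\mathcal S=B^\times\backslash\widehat B^\times/\widehat F'^\times U\to\cO.
\]
We shrink $U$ at $v_0$ so that its image in $\mathrm{PGL}_2(F'_{v_0})$ is torsion-free. At split places we identify $K'^\times_v$ with the diagonal torus. Form $\mathcal D_n$ by \eqref{vector}, using the split places below $p$ and $Q_n$. Let $\Theta$ be the limit of the finite sums $\sum_t\Psi_n(t)(\mathcal D_n\phi)(t)$ over the corresponding ring class groups.

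At a split place, the local term in Waldspurger's formula \cite{Wal} is the product of the two zeta integrals computed in \S\ref{mellin}. At the other places the data are fixed and the local terms are non-zero. Hence $L(x)\doteq c\,\Theta(x)\Theta(x^{-1})$ for a constant $c$, which includes the Euler factors at the non-split members of $Q$. Therefore $\Theta(z^{\pm1})\ne0$.

\textbf{Step 2.} \emph{The choice of a prime.}
There is $g_0\in G_{F'}\setminus G_{K'}$ such that $\rho(g_0)$ has eigenvalues $1,\beta$ with $\beta^2\neq1$. Indeed, multiply an inertia element at $p$ by one at a prime ramified in $K'$. For $h\in\bN$,
\[
b^*((hg_0)^2)=b^*(h)+b^*(g_0hg_0^{-1})+b^*(g_0^2).
\]
The first two terms are non-zero equivariant homomorphisms into representations isomorphic to $W_{z^{-1}}$ and $W_z$. These are irreducible and not isomorphic, since $z^2\ne1$. So the joint image spans $V\oplus V$. We can thus choose $g=hg_0$ such that $b^*(g^2)\ne0$ in the line $W_{z^{-1}}/(g^2-1)$. Here $z(g^2)=1$, as $z$ is anticyclotomic.

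Take an ultraprime $(\ell_n)$ of $F'$ with Frobenius $g$. Fix $m$, and consider almost all $n$. The prime $\ell=\ell_n$ is inert in $K'$; let $\lambda$ be the prime above it. The Hecke eigenvalue $a_\ell$ and the norm of $\ell$ satisfy $a_\ell\equiv1+N\ell$ and $N\ell\equiv\beta$ modulo $\varpi^m$. Call an element \emph{negligible} if it is killed by a power of $p$ independent of $m$ and $n$.

\textbf{Step 3.} \emph{Level raising.}
Consider the Shimura curve for the quaternion algebra ramified at $\ell$ and at all real places but one. Take level $\widehat F'^\times U$ away from $\ell$ and maximal level at $\ell$, and let $J$ be the Jacobian. We use the following consequences of \v{C}erednik--Drinfeld uniformization \cite[\S1]{N2}.
\begin{itemize}
\item Over $K'_\lambda$ the curve has a regular semistable model, and $J$ has split toric reduction.
\item The dual graph is bipartite, with vertex set $\mathcal S\times\Z/2$ and adjacency operator $T_\ell$.
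\item CM points of conductor prime to $\ell$ reduce to the vertices given by the same ideles. This is compatible with the action of $\widehat K'^\times$ and with the Hecke operators away from $\ell$.
\end{itemize}
Place $\phi$ on both copies of $\mathcal S$. The Laplacian kills it modulo $\varpi^m$. So $\phi$ defines a homomorphism from the component group of $J$ to $\cO/\varpi^m$.

Let $\cT=T_pJ\otimes\cO$, with toric part $\cT^{\mathrm{tor}}$. After a choice of generator of tame inertia, the component group tensored with $\cO$ is a quotient of $\cT^{\mathrm{tor}}$. Define
\[
\phi^\sharp:\cT\xrightarrow{\ \Fr_\lambda-1\ }\cT^{\mathrm{tor}}\xrightarrow{\ \phi\ }\cO/\varpi^m .
\]
On $\cT^{\mathrm{tor}}$ this equals $(\beta^2-1)\phi$. It factors through $\cT/I\cT$, where $I$ is generated by $\varpi^m$ and the $T_v-a_v$ for $v\nmid\n v_0\ell$.

\textbf{Step 4.} \emph{Equivariant maps.}
Let $R=\cO[G_{F'}]$, and put $r^*=\tr\rho(r)-r$ for $r\in R$. By the Eichler--Shimura relation, $\sigma^*=\det\rho(\sigma)\,\sigma^{-1}$ on $\cT/I\cT$ for all $\sigma\in G_{F'}$. As in \cite{BLR}, it follows that $(rr')^*=r'^*r^*$ on this module.

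If $\rho(r)=0$, this gives $rr'=r'^*r$ for all $r'$. Computing $rr_1r_2$ in two ways, we get $[r_1,r_2]r=0$. Now $[r_1,r_2]^2$ acts as the scalar $\Delta=-\det\rho([r_1,r_2])$, which is non-zero for suitable fixed $r_1,r_2$. Thus $\Delta\ker\rho$ kills $\cT/I\cT$.

Fix $k$ with $\varpi^k\End(T)\subset\rho(R)$, and a basis $e_1,e_2$ of $T$. For $e^*\in\Hom(T,\cO)$ choose $r\in R$ with $\rho(r)=\varpi^ke_i\otimes e^*$. The formula $e^*(\pi_i(a))=\Delta\phi^\sharp(ra)$ defines $G_{F'}$-equivariant maps $\pi_1,\pi_2:\cT/I\cT\to T/\varpi^m$. They satisfy
\begin{equation}\label{trace}
e_1^*\pi_1+e_2^*\pi_2=\Delta\varpi^k\phi^\sharp .
\end{equation}

\textbf{Step 5.} \emph{Global reciprocity.}
The operator $\mathcal D_n$ defines a divisor of CM points, with coefficients in $\cO$, over a ring class field $H$ in which $\lambda$ splits completely. Apply $T_v-Nv-1$ for a fixed good prime $v$ which acts trivially on the set of connected components. This gives a point of $J(H)\otimes\cO$, and multiplies $\Theta$ by $a_v-Nv-1\ne0$.

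Take the Kummer class of this point, apply $\pi_i$, twist by $z$, and corestrict. We obtain $c_i\in H^1(K',T/\varpi^m\otimes z)$, unramified outside $p\n v_0\ell$ and $Q_n$. The ramification of a Kummer class at $\lambda$ is the image of the point in the component group. Hence, by \eqref{trace}, the singular parts satisfy
\begin{equation}\label{sing}
e_1^*\partial_\lambda c_1+e_2^*\partial_\lambda c_2\equiv c'\,\Theta(z^{\pm1})\pmod{\varpi^m},
\end{equation}
where $c'\ne0$ has valuation independent of $m$ and $n$.

Let $v\mid p$. The localization of $\cT$ at $(\varpi,I)$ is ordinary at $v$, so the Kummer class has unramified image in its unramified quotient. The maps $\pi_i$ respect the ordinary filtrations, because $\omega$ is ramified. Corestriction factors through coinvariants. So the image of $c_i$ in $H^1(K'_v,T_v^-/\varpi^m\otimes z)$ is killed by the exponent of $(T_v^-/\varpi^m\otimes z)_{G_{K'_v}}$. As $z$ is clean, this image is negligible. So is the local pairing of $c_i$ with $b^*$ at $v$.

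The class $b^*$ is locally trivial at $Q$. It is also locally trivial at the primes dividing $\n v_0$, where the unramified cohomology of $W_{z^{-1}}$ vanishes. Global reciprocity now shows that $\langle\partial_\lambda c_i,b^*(\Fr_\lambda)\rangle$ is negligible. By Step 2 and local duality, $\partial_\lambda c_i$ is negligible. For large $m$ this contradicts \eqref{sing}.
\end{proof}

\section{The divisibility}\label{S5}

We now prove Theorem \ref{B}, first over a CM field and then over $F$.

\subsection{Setting}\label{setting}

Let $F_0$ be an admissible totally real field of even degree, unramified at $p$, with a prime $\p\mid p$ of local degree at least $2$. Let $K/F_0$ be a CM extension, split at the primes dividing $p\n$ and ramified at some finite prime. Let $\Gamma^-$ be the maximal torsion-free quotient of the Galois group of the ring class tower of conductor $\p^\infty$. Its rank is at least $2$. Fix a surjection $\xi_-:\Gamma^-\to\Z_p$.

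Let $\chi\ne1$ be a character of $G_{F_0}$ of $p$-power order which is totally ramified at $\p$. Let $F_2$ be the field it cuts out, $F_1$ the subfield of index $p$, and $K_i=KF_i$. Define $\Gamma_1^-$ for $K_1$ and the unique prime of $F_1$ above $\p$. The transfer induces an injection $\Ver:\Gamma^-\to\Gamma_1^-$.

The degree of $F_1$ is even, and the primes dividing $\n$ split in $K_1$. By the theorem of Cornut and Vatsal \cite[Theorem 1.4]{CV}, $L(\f_{K_1},\nu,1)\neq0$ for some character $\nu$ of $\Gamma_1^-$ of finite order. Thus $L^{K_1}$ is a non-zero power series on $\Gamma_1^-$, and it has finitely many irreducible factors. There are only countably many $\chi$. So every $g_-\in G_K$ whose image in $\Gamma^-$ avoids a countable union of lines has the following property:
\begin{equation}\label{generic}
\parbox{0.8\textwidth}{for every $\chi$ and every root of unity $\zeta$, the element $L^{K_1}$ does not vanish identically on any component of $\{\nu:\nu(\Ver g_-)=\zeta\}$.}
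\end{equation}

For every large $N$, we can choose such a $g_-$ which also satisfies
\begin{equation}\label{gminus}
\xi_-(g_-)=p^N,\qquad\rho(g_-)=1,\qquad g_-\text{ fixes $F_0^{\mathrm{ab}}$ and every }K_m^{\mathrm{Kum}}.
\end{equation}
To see this, let $\sigma\in G_{F_0}\setminus G_K$ be an inertia element at a prime ramified in $K$. For $h\in G_K$, the commutator $[h,\sigma]$ has image $h^2$ in $\Gamma^-$. It lies in $\ker\rho$, and it fixes $F_0^{\mathrm{ab}}$ and the $p$-power roots of the units of $F_0$, hence of $K$. If $p^N$ kills the $p$-class group of $K$, then $[h,\sigma]^{p^N}$ fixes every $K_m^{\mathrm{Kum}}$.

When we apply \S\ref{lead} over $K$, we take each $\lambda_j$ of degree one over $F_0$, with conjugate $\bar\lambda_j$. We take $\xi_j$ to be the difference between a character ramified only at $\lambda_j$ and its conjugate. So $\xi_j$ is anticyclotomic.

\subsection{The formula at characters of finite order}

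Let $\chi$ be as above and unramified outside $p$ and a finite set $Q$ of primes not dividing $\n$. Suppose that $g_+\in G_K$ is an inertia element at a prime of $Q$ such that $\chi(g_+)$ generates the image of $\chi$. Let $\cF$ be the family over $K$ given by $\xi_-$, $Q$ and $y=\chi$. Form $\cF'$ from the constant sequences
\[
g_j=h_jg_+g_-,\qquad h_j\in G_K'',\quad\rho(h_j)=\tau .
\]

\begin{prop}\label{finite}
Let $\nu$ be a character of finite order which factors through $\xi_-$ and satisfies $\chi(g_+)\nu(g_-)=1$. Assume that $\delta(A')(\chi\nu)\neq0$, and that $A(\chi^a\nu)L(\chi^a\nu)\ne0$ for all $a$ prime to $p$. Then \eqref{star} holds at $\chi\nu$.
\end{prop}
\begin{proof}
We first prove the corresponding formula over $K_1$. Put $q=[K_1:K]$ and $\theta=\chi|_{G_{K_1}}$, which has order $p$. Consider over $K_1$ the anticyclotomic family given by $\Gamma_1^-$ and the $\xi_j$, together with its twists by the powers of $\theta$. We mark its elements with a subscript $1$.

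The ultraprimes $\lambda_j$ are inert in $K_1$, with Frobenius $g_j^q$. The image of $g_j^q$ in $\Gamma_1^-$ is $\Ver(g_j)=\Ver(g_-)$, because $\Ver(g_+)=g_+^q$ is an inertia element away from $p$. Let $\mathcal Y$ be the component of $\{\nu':\nu'(\Ver g_-)=\nu(g_-)^q\}$ which contains $\nu|_{G_{K_1}}$. For $\nu'\in\mathcal Y$ we have
\begin{equation}\label{separate}
\theta^a\nu'(\Fr_{\lambda_j})=\chi(g_+)^{q(a-1)},\qquad
\theta^a\nu'(\Fr_{\bar\lambda_j})=\chi(g_+)^{q(a+1)}.
\end{equation}
So the new Euler factors vanish at $\theta^a\nu'$ only if $a\equiv\pm1\pmod p$.

None of the functions $L_1(\theta^a\nu')$, for $a\in\Z/p$, vanishes identically on $\mathcal Y$. For $a=0$ this is \eqref{generic}. For $a\ne0$, evaluate at $\nu$ and use Proposition \ref{formal} (2). The same factorization shows that $\delta(A_1')(\theta\nu)\ne0$. Indeed, its factors are indexed by $\chi^a\nu$ with $a\equiv1\pmod p$, and only $\chi\nu$ has a vanishing Euler factor. Hence the points $\nu'\in\mathcal Y$ of finite order at which all these functions are non-zero are Zariski dense in $\mathcal Y$.

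Fix such a point, and work in the local ring at $(\nu',0)$, with variable $z$. Over $K_2$ the character $\theta$ is trivial, so the restricted family is anticyclotomic. By Proposition \ref{formal} (2), $A_1'(\theta z)$ divides the algebraic element over $K_2$. By \eqref{separate} and the choice of $\nu'$, the analytic element over $K_2$ is a unit times
\[
L_1'(\theta z)L_1'(\theta^{-1}z)\doteq L_1'(\theta z)L_1'(\theta^{-1}z^{-1})\doteq L_1'(\theta z)^2 .
\]
The first relation comes from conjugation by $\Gal(K_1/F_1)$, and the second from Proposition \ref{formal} (3).

Near $(\nu',0)$, the hypotheses of Theorem \ref{support} for $K_2/F_2$ fail only on the sets $\{s_j=t_j=0\}$, which have codimension $2$. Therefore every prime factor of $A_1'(\theta z)$ divides $L_1'(\theta z)$. By Lemma \ref{shape}, the initial form of $A_1'(\theta z)$ is a non-zero multiple of $t_1\cdots t_r$. So $A_1'(\theta z)$ is square-free, and it divides $L_1'(\theta z)$. Lemma \ref{regular} gives \eqref{star} over $K_1$ at $\theta\nu'$. By density it holds on all of $\theta\mathcal Y$, and in particular at $\theta\nu$.

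Finally, restrict to the characters coming from $K$. Near $(\chi\nu,0)$ the factors with $\chi^a\ne\chi$ are units. So there are units $b,b'$ of $\Lambda'$ and $P_0$ of $\Lambda$, localized at this point, such that
\[
A_1'=bA',\qquad L_1'=b'L',\qquad P_0A_1=b|_{t=0}\,A,\qquad P_0L_1=b'|_{t=0}\,L .
\]
Since $A'(\chi\nu,t)\in(t_1,\dots,t_r)^r$, the formula over $K_1$ is equivalent to \eqref{star} at $\chi\nu$.
\end{proof}

\subsection{Divisibility over the CM field}

\begin{prop}\label{overK}
On the restriction to $K$ of any tower $\cF_0$ over $F_0$, the element $A$ divides $L$ after inverting $p$.
\end{prop}
\begin{proof}
We may extend $\cF_0$. Apply Corollary \ref{nonzero} to $\f_{F_0}$ and to its twist by the character of $K/F_0$. We may then assume that $A\ne0$. We may also assume that $L\ne0$.

\textbf{Step 1.} \emph{Two more variables.}
Make an auxiliary step over $F_0$, with character $\xi_+$ and inertia element $g_+$. Its ultraprime splits in $K$. Add the cyclotomic character to $\xi_+$, so that $\xi_+$ becomes totally ramified at $\p$. Restrict to $K$ and adjoin $\xi_-$. We get a family $\cF$ whose group has generators $\gamma_0,\dots,\gamma_s,\gamma_+,\gamma_-$, where $\gamma_0,\dots,\gamma_s$ come from $\cF_0$. Its elements $A$ and $L$ are non-zero.

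A point of finite order can be written $\chi\nu$, with $\chi(\gamma_-)=1$ and $\nu$ factoring through $\xi_-$. Let $p^{n_0},\dots,p^{n_s},p^{n_+},p^{n_-}$ be the orders of its coordinates. Expand a non-zero element of $\Lambda$ in the variables $\gamma_i-1$. Order its terms lexicographically, first by the valuation of the coefficient and then by the exponents. If $n_0$ and all successive differences of the $n_i$ are large, the first term has strictly smaller valuation at $\chi\nu$ than all the others. So the element does not vanish there. Replacing $\chi$ by $\chi^a$, with $a$ prime to $p$, does not change the $n_i$.

Take $N$ large in this sense for $AL$, and choose $g_-$ as in \S\ref{setting}. Put $g=g_+g_-$. The locus $\cX$ of \S\ref{lead} is then the irreducible hypersurface
\[
\cX=\{x:x(\gamma_+)x(\gamma_-)^{p^N}=1\}.
\]
The preceding paragraph, applied also to power series on $\cX$, shows that the points $\chi\nu\in\cX$ of finite order with
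\begin{equation}\label{dominant}
n_+>\max(n_0,\dots,n_s),\qquad A(\chi^a\nu)L(\chi^a\nu)\ne0\quad\text{for all $a$ prime to $p$}
\end{equation}
are Zariski dense in $\cX$.

\textbf{Step 2.} \emph{A diagonal choice of primes.}
Let $x\in\cX$ be clean with $x(\gamma_+)\ne1$. Let $g_j=h_jg$ be given by Proposition \ref{unit}. At an ultraprime $\bar\lambda_j$ the Euler factor will have the value $(1-x(\gamma_+)^2)^2\ne0$. So every choice of the $\lambda_j$ gives $\delta(A')(x)\ne0$.

Fix $n$, and keep $\xi_-$ as a $\Z_p$-valued character. Let $A_n$ and $L_n$ be the elements at level $n$. For $m\ge n$ choose primes $\lambda_{j,n,m}$ whose Frobenius elements agree with $g_{j,n}$ on $K_m^{\mathrm{Kum}}$ and on the data at level $n$, and tend to $g_{j,n}$ as $m\to\infty$. Adjoining the corresponding characters of order $p^m$ gives normalized elements $A'_{n,m}$ and $L'_{n,m}$. Put
\[
D_{n,m}=\delta(A'_{n,m})\big(\delta(A'_{n,m})L_n-\delta(L'_{n,m})A_n\big),
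\]
which is defined modulo $p^m$.

Consider the finitely many points of $\cX$ of order at most $p^n$ which satisfy \eqref{dominant} with $A_nL_n$ in place of $AL$. At level $n$ each of them is a genuine character $\chi\nu$ of $G_K$. Moreover $\chi$ is totally ramified at $\p$, and $\chi(g_{+,n})$ generates its image. Proposition \ref{finite}, applied with $m$ as the running index, shows that $D_{n,m}\to0$ at each of these points. Choose $m=m(n)$ such that all these values are divisible by $\varpi^n$, and set $\lambda_j=(\lambda_{j,n,m(n)})_n$.

In the resulting family, $\delta(A')(\delta(A')L-\delta(L')A)$ vanishes at all points satisfying \eqref{dominant}. These are dense in $\cX$, and $\delta(A')(x)\ne0$. Hence
\[
\delta(A')L=\delta(L')A\quad\text{on }\cX,
\]
and $A|_\cX$ divides $L|_\cX$ in the local ring at $x$.

\textbf{Step 3.} \emph{Specialization.}
By the proof of Lemma \ref{clean}, such points $x$ exist on every prime divisor of $\cX$ not contained in $\{\gamma_+=1\}$. The remaining divisors are $\{\gamma_-=\zeta\}$ with $\zeta^{p^N}=1$. The one with $\zeta=1$ is the space of points of $\cF_0$. The others do not meet it, and $A$ does not vanish identically on it. So $L/A$ is regular on $\cX$ along this divisor. Restricting to it proves the proposition.
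\end{proof}

\subsection{Descent}

\begin{lem}\label{descent}
Let $M'/M$ be a quadratic extension with character $\eta$, unramified above $p$ and ramified at some prime not dividing $\n$. Assume that the cyclotomic $p$-adic $L$-function of $\f_M\otimes\eta$ is non-zero. If $A\mid L$ after inverting $p$ on the restriction to $M'$ of every tower over $M$, then the same holds on every tower over $M$.
\end{lem}
\begin{proof}
Let $x$ be a clean point of a tower over $M$. Make an auxiliary step, with inertia element $g_0$. Let $\sigma$ be an inertia element at a prime not dividing $p\n$ with $\eta(\sigma)=-1$. Apply Proposition \ref{unit} to $x$ and $g=\sigma g_0$, taking $\xi_j$ ramified only at $\lambda_j$. Then $\cF'$ is a tower, and $\cX$ is the space of points of the original tower.

The $\lambda_j$ are inert in $M'$, so the Euler factors of $\f_M\otimes\eta$ at the $\lambda_j$ equal $4$ on $\cX$. Therefore the analytic element $L'_\eta$ of $\f_M\otimes\eta$ is not identically zero on $\cX\times\{0\}$. By the assumption and Proposition \ref{formal} (2), $A'$ divides $L'L'_\eta$. So Lemma \ref{regular} applies on a dense open subset of $\cX$, and $\delta(A')L=\delta(L')A$ on $\cX$.

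Since $\delta(A')(x)\ne0$, the element $A$ divides $L$ at $x$. We conclude by Lemma \ref{clean}, as $\Lambda[1/p]$ is a unique factorization domain.
\end{proof}

\begin{thm}\label{thm:div}
On every tower over $F$, $A$ divides $L$ in $\Lambda[1/p]$. Consequently $\Char X(\f)$ divides $\mathscr L_p(\f)$ in $\cO[[\Gamma]][1/p]$.
\end{thm}
\begin{proof}
We use the theorem of Friedberg and Hoffstein \cite[Theorem A]{FH}. It says that a cuspidal representation of $\GL_2$ which is not self-contragredient has infinitely many quadratic twists with non-zero central value and with prescribed components at finitely many places.

Let $\chi_0\neq1$ be a character of $\Gamma$ of finite order. Applying the theorem to $\f\otimes\chi_0$, we find a totally real quadratic extension $F_0/F$, inert above $p$, which satisfies the hypotheses on $M'/M$ in Lemma \ref{descent}. Applying it to $\f_{F_0}\otimes\chi_0$, we find a CM extension $K/F_0$, split at the primes dividing $p\n$, which also satisfies them. Now use Proposition \ref{overK} once and Lemma \ref{descent} twice. The last assertion follows from Proposition \ref{formal} (1).
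\end{proof}

\section{The main conjecture}\label{S6}

From now on we assume the hypotheses of Theorem \ref{A}, and identify $\psi$ with its Teichm\"uller lift.

The form $\f$ has no complex multiplication. Indeed, suppose that $\rho\simeq\rho\otimes\eta$ with $\eta$ quadratic. Then $\eta$ is unramified above $p$. Reduction modulo $\varpi$ gives $\eta=\omega\psi^{-2}$, which is ramified there.

\subsection{Canonical periods}\label{period}

Let $\Sigma$ be a finite set of primes not dividing $p$, containing the divisors of $\n$ and a further prime $v_1$. Let $\E$ be the Eisenstein series of weight $2$ with $L$-function $L(\psi,s)L(\psi^{-1},s-1)$. Let $\f_\Sigma$ and $\E_\Sigma$ be obtained by removing the Euler factors at $\Sigma$. They have a common level $K_1(\mathfrak N)$, with $\mathfrak N$ supported on $\Sigma$.

Let $Y$ be the Hilbert modular variety of a sufficiently small level $U\subset K_1(\mathfrak N)$ which is maximal at $p$. Let $\widetilde H$ be $H^d(Y,\cO)$ modulo torsion. A superscript $+$ denotes the part on which the components of $\GL_2(F\otimes\mathbb R)$ act trivially. We define $\Omega_\f$, up to $\cO^\times$, by requiring
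\[
\delta_\f=[(2\pi\sqrt{-1})^d\,\f_\Sigma\,dz]^+/\Omega_\f
\]
to lie in $\widetilde H\setminus\varpi\widetilde H$. Over $F$ we now normalize $L$ with $\Omega=\Omega_\f$.

\subsection{The two elements modulo $\varpi$}

Consider a tower over $F$. By Deligne--Ribet \cite{DR}, the values $L^{pQ_n}(\psi^{-1}\chi,0)$ are interpolated by an element of $\cO[\cG/p^n]$. Let $L_\psi\in\Lambda$ be the limit of these elements, and let $\iota$ be the involution of $\Lambda$ inverting $\cG$. Put $P_\Sigma=\prod_{v\in\Sigma}P_v$ and
\[
L_\E=L_\psi L_\psi^\iota\prod_{v\in\Sigma}\big(1-\psi^{-1}(v)\Psi(\Fr_v)\big)\big(1-Nv^{-1}\psi(v)\Psi(\Fr_v)\big),
\]
where $\psi^{\pm1}(v)=0$ if $\psi$ is ramified at $v$. All these Euler factors are non-zero modulo $\varpi$, because no prime splits completely in $F_\infty$.

\begin{prop}\label{algcong}
On every tower, $P_\Sigma A\doteq L_\E$ in $\Lambda/\varpi$.
\end{prop}
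\begin{proof}
The element $P_\Sigma A$ is the determinant of the Selmer complex with no condition at $\Sigma\cup Q$. Inertia at $p$ distinguishes the two constituents of $T/\varpi$, and $T_v^-/\varpi\simeq\psi$. Hence, modulo $\varpi$, this complex is an extension of the following two:
\begin{itemize}
\item the complex of $\cO(1)\otimes\psi^{-1}\Psi$, with no condition at $p$, $\Sigma$ or $Q$;
\item the complex of $\psi\Psi$, with the zero condition at $p$ and no condition at $\Sigma\cup Q$.
\end{itemize}
Since $\psi$ is totally odd, each is represented by a square matrix.

Impose the unramified condition at $\Sigma$, which removes the Euler factors in $L_\E$. The determinant of the first complex is then $L_\psi$. At each level $n$ this is the equivariant main conjecture for abelian extensions of totally real fields. That conjecture is proved without any hypothesis on $\mu$ in \cite[Theorem 1.1]{JN}, building on \cite{DK}.

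With the zero condition at $Q$, the second complex is dual to the $\iota$-twist of the first, so its determinant is $L_\psi^\iota$. The local complex at $v\in Q$ is a Koszul complex on two elements of $\Lambda$, one of which is non-zero. Its Euler characteristic at each prime of height one is $0$. So relaxing the condition at $Q$ does not change the determinant.
\end{proof}

The next lemma replaces the hypothesis $\mu=0$.

\begin{lem}\label{mu}
There is a tower on which $L_\psi\not\equiv0\pmod\varpi$.
\end{lem}
\begin{proof}
The field $F_n^{\mathrm{Kum}}$ is a $p$-extension of $F(\mu_p)$, and $F(\mu_p)/F$ is totally ramified above $p$. So there is a split $g_0\in\bG$ with $\psi(g_0)\ne1$. By Lemma \ref{image} (3), we can make a step from the cyclotomic family at an ultraprime with Frobenius in $\bH g_0$.

Let $x$ be the tautological character of $\Gamma$ with values in the fraction field of $\kappa[[\Gamma]]$. Put $W=\omega\psi^{-1}x$ and $W^*=\psi x^{-1}$. Then $W^*$ has no local invariants at $p$ or $Q$. So, at $x$, the groups $H^1$ and $(H^2)^\vee$ of the complex with determinant $L_\psi$ are Selmer groups of $W$ and $W^*$. They have the same dimension $r$.

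Let $\bN_0$ be the group of split elements in $\ker\psi$. It acts trivially on $W$ and $W^*$. The element $g_0$ is central modulo $\bN_0$, and it acts on $W$ and $W^*$ by scalars in $\kappa\setminus\{1\}$. So non-zero classes restrict to non-zero homomorphisms on $\bN_0$.

Their kernels have index at least $3$. As in Proposition \ref{unit}, we find $g_1,\dots,g_r\in\bN_0$ at which both evaluation maps are bijective. The cocycles vanish on $\bH$, so we may assume that the eigenvalues of the $\rho(g_j)$ are not roots of unity. Make steps at ultraprimes with Frobenius $g_j$. The Bockstein computation in Proposition \ref{unit} shows that the new $L_\psi$ vanishes to order exactly $r$ on the curve $t_1=\dots=t_r$ through $x$. This curve has characteristic $p$, which proves the lemma.
\end{proof}

\subsection{Equality of characteristic ideals}

\begin{thm}\label{thm:main}
We have $\mathscr L_p(\f)\in\cO[[\Gamma]]$ and $\Char X(\f)=(\mathscr L_p(\f))$.
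\end{thm}
\begin{proof}
Take a tower as in Lemma \ref{mu}. Theorem \ref{ancong}, proved in the next section, says that $L\in\Lambda$ and that $P_\Sigma L\doteq L_\E$ in $\Lambda/\varpi$. With Proposition \ref{algcong} this gives
\[
A\doteq L\ne0\quad\text{in }\Lambda/\varpi .
\]
By Theorem \ref{thm:div}, $L=RA$ with $R\in\Lambda[1/p]$. Since $\varpi\nmid A$, we have $R\in\Lambda$. Its reduction modulo $\varpi$ is a unit, so $R$ is a unit. Specialize to the cyclotomic family one step at a time, cancelling the non-zero Euler factors.
\end{proof}

\begin{cor}\label{BSD}
Let $E/F$ be a modular elliptic curve whose newform $\f$ satisfies the hypotheses of Theorem \ref{A}. Then $\Sel_{p^\infty}(E/F)$ is finite if and only if $L(E/F,1)\ne0$. In that case
\[
\ord_p\frac{L(E/F,1)}{\Omega_\f}=\ord_p\Big(\#\Sel_{p^\infty}(E/F)\cdot\prod_vc_v(E)\Big),
\]
where the $c_v(E)$ are the Tamagawa numbers.
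\end{cor}
\begin{proof}
Combine Theorem \ref{thm:main} with Mazur's control theorem and the Euler characteristic formula \cite[Theorems 1.2 and 4.1]{Gr}. The factor $\prod_{v\mid p}(1-\alpha_v^{-1})^2$ occurs on both sides. Also $E(F)[p]=0$, because neither residual character is trivial.
\end{proof}

\begin{ex}\label{example}
Let $F$ be a real quadratic field in which $5$ is unramified. Take an elliptic curve over $F$ with a rational point of order $5$ and good reduction above $5$. It is ordinary there, and modular by \cite{FLS}. Theorem \ref{A} applies with $p=5$ to its twist by any totally odd quadratic character $\psi$ unramified above $5$. In general the field cut out by $\psi$ is not abelian over $\Q$, so the Ferrero--Washington theorem does not apply to it.
\end{ex}

\section{Congruences between cohomology classes}\label{S7}

It remains to prove the following form of the congruence of \cite{H1}.

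\begin{thm}\label{ancong}
On every tower over $F$, $L\in\Lambda$ and $P_\Sigma L\doteq L_\E$ in $\Lambda/\varpi$.
\end{thm}

\subsection{The Eisenstein class}

\begin{prop}\label{classes}
The class $\delta_\E=[\E_\Sigma\,dz]$ lies in $\widetilde H\setminus\varpi\widetilde H$, and its reduction modulo $\varpi$ lies in the image of the $\f_\Sigma$-part of $\widetilde H$.
\end{prop}
\begin{proof}
The variety $Y$ has a smooth toroidal compactification over $\Z_p$, whose boundary is a relative divisor with normal crossings. Let $\widetilde M$ be its logarithmic de Rham cohomology in degree $d$, with coefficients in $\cO$ and modulo torsion.

Since $d\le p-2$, Faltings' comparison theorem \cite[Theorem 5.3]{Fa} identifies $\widetilde H$ with the image of $\widetilde M$ under the exact functor of Fontaine and Laffaille. This is compatible with the Hecke correspondences away from $p$. The direct summand $\Fil^d\widetilde M$ is the space of modular forms of weight $2$ over $\cO$. For these facts see \cite[\S\S7.1--7.3]{H1}.

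For $h=\f$ or $\E$, let $\widetilde H_h$ and $\widetilde M_h$ be the saturated sublattices of $K_1(\mathfrak N)$-invariant classes with the Hecke eigenvalues of $h_\Sigma$ away from $p$. These eigenvalues include $U_v=0$ for $v\in\Sigma$.

The space $H^d(Y,\C)$ is spanned by cuspidal classes, invariant forms and holomorphic Eisenstein series \cite[Chapter III]{Fr}. The operator $U_{v_1}$ is invertible on the invariant forms of level $K_1(\mathfrak N)$. By multiplicity one and $q$-expansions, $\widetilde H_\E$ and $\widetilde H_\f^+$ therefore have rank one. In particular $\widetilde M_\E=\cO\E_\Sigma$.

The $q$-expansions of $\E_\Sigma$ and $\f_\Sigma$ are congruent and have no constant term. By the $q$-expansion principle, $\E_\Sigma\equiv\f_\Sigma$ in $\widetilde M/\varpi$. Thus $\widetilde M_\E/\varpi$ is a subobject of $\widetilde M_\f/\varpi$. By exactness, $\widetilde H_\E/\varpi\subset\widetilde H_\f/\varpi$.

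It remains to see that $\delta_\E$ generates $\widetilde H_\E$. Let $e$ be a generator. As $\widetilde M_\E$ has rank one and weight $d$, the comparison isomorphism takes $\E_\Sigma$ to a unit multiple of $t^d\otimes e$, where $t$ is Fontaine's period. That isomorphism is compatible with the weight spectral sequence of the boundary \cite{Ya}, hence with iterated residues at the zero-dimensional strata. So the Betti residues of $e$ are the constant terms of $\E_\Sigma$, up to units. The same is true of $\delta_\E$, and some constant term is non-zero. Hence $\delta_\E\in\cO^\times e$.
\end{proof}

\subsection{Proof of Theorem \ref{ancong}}

We close up the toric cycles, so that the congruence can be evaluated on them without any hypothesis on torsion.

\textbf{Step 1.} \emph{Removing constant terms.}
The constant term of $\E_\Sigma$ is a factorizable section of an induced representation. Its component at $v_1$ vanishes at $1$, because the Kirillov function there has compact support. On the value at $w$, the element $a(\varpi_{v_1})$ acts by a scalar $c\in\cO^\times$. Apply $a(\varpi_{v_1})-c$ to both forms. We get integral classes $\delta_\f'$ and $\delta_\E'$ on a variety $Y'$ of fixed level.

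Let $\partial'$ be the union of the Borel--Serre boundary components on which the constant term of the new Eisenstein series vanishes. Both forms decrease rapidly there, so they define classes in $H^d(Y',\partial';\C)$. The operators \eqref{vector} have no component at $v_1$. Hence both ends of all the cycles of \S\ref{mellin} lie in $\partial'$.

The $\Psi_n$-weighted sums of these cycles have a limit
\[
Z(\alpha)\in H_d(Y',\partial';\cO)^+\otimes\Lambda .
\]
Define $Z(\psi)$ in the same way, with $\psi(v)$ in place of $\alpha_v$. As $\alpha_v\equiv\psi(v)$, we have $Z(\alpha)-Z(\psi)=\varpi Z'$. Here $Z'$ is a limit of the same kind, formed with other $\cO$-linear combinations of translations at $p$.

\textbf{Step 2.} \emph{The three limits have boundary zero.}
Fix $v\in Q$. The level of $Y'$ is maximal at $v_n$, and $a(t)u(\varpi_{v_n}^{-1})=u(t\varpi_{v_n}^{-1})a(t)$. Each boundary component is a bundle of tori. Multiplying $t$ by a unit at $v_n$ translates the first end of the cycle by a point of the fibre of order prime to $p$. A fibrewise isogeny of degree prime to $p$ identifies the two tori, and it is an isomorphism on homology with coefficients in $\cO$. So the class of this end does not change. Applying $w$ gives the same conclusion for the other end.

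The boundary at level $n$ is therefore a multiple of \eqref{norm}, which tends to $0$. Since $\Lambda$ is flat over $\cO$, the cycles $Z(\alpha)$, $Z(\psi)$ and $Z'$ lift to $H_d(Y',\cO)^+\otimes\Lambda$. Their pairings with $\delta_\f'$ and $\delta_\E'$ thus lie in $\Lambda$, and depend only on the absolute classes.

\textbf{Step 3.} \emph{The pairings.}
Put $P=\Psi(\Fr_{v_1})^{-1}-c$, which is non-zero modulo $\varpi$. We claim that
\begin{equation}\label{pairings}
\langle\delta_\f',Z(\alpha)\rangle\doteq PP_\Sigma L,\qquad\langle\delta_\E',Z(\psi)\rangle\doteq PL_\E .
\end{equation}
The first relation is the definition of $L$. For the second, the computation \eqref{value} gives, apart from $P$, the factors at $\Sigma$ and units, the values
\[
(2\pi\sqrt{-1})^{-d}\prod_{v\mid p}\gamma(1,\psi_v\chi_v)^{-1}\cdot L^{pQ_n}(\psi\chi,1)\,L^{pQ_n}(\psi^{-1}\chi,0).
\]
By the functional equation of $L(\psi\chi,s)$, this is a unit times
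\[
\prod_{v\in Q_n}\gamma(1,\psi_v\chi_v)\cdot L^{pQ_n}(\psi^{-1}\chi^{-1},0)\,L^{pQ_n}(\psi^{-1}\chi,0).
\]
If $\chi$ is ramified at $v\in Q_n$, the factor at $v$ is the value at $\chi$ of a unit of the group ring, given by a Gauss sum. At unramified $\chi$ that unit has the value $-\psi\chi(v)/Nv$, whereas
\[
\gamma(1,\psi_v\chi_v)=-\frac{\psi\chi(v)}{Nv}+\frac{1-Nv^{-1}}{1-\psi\chi(v)^{-1}} .
\]
The denominator of the last term cancels the Euler factor of $L^{pQ_n}(\psi^{-1}\chi^{-1},0)$ at $v$. So this term contributes \eqref{norm} times an integral element, and it disappears in the limit. This proves \eqref{pairings}.

\textbf{Step 4.} \emph{Conclusion.}
We have $L_\E\ne0$ on the tower of Lemma \ref{mu}. So \eqref{pairings} shows that the line $\widetilde H_\E$ has sign $+$. Project the inclusion of Proposition \ref{classes} to the $+$ part. Since $\widetilde H_\f^+=\cO\delta_\f$, we get $\delta_\f\equiv u\delta_\E\pmod{\varpi\widetilde H}$ for some $u\in\cO^\times$. Therefore, on any tower,
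\[
\langle\delta_\f',Z(\alpha)\rangle\equiv\langle\delta_\f',Z(\psi)\rangle\equiv u\langle\delta_\E',Z(\psi)\rangle\pmod{\varpi\Lambda}.
\]
Since $\varpi\nmid PP_\Sigma$, \eqref{pairings} gives $L\in\Lambda$. Cancelling $P$ in $\Lambda/\varpi$ gives the congruence. \qed

\end{document}
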